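\documentclass[11pt,twoside]{amsart}

\title{Algebraic models of triangulable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary: 14P25, 57Q15; secondary: 57P05, 57R90}
\keywords{real algebraic set, triangulation, homology manifold, stratifold, bordism}

\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zz}{\Z/2}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hD}{\widehat{D}}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Ex}[Def]{Example}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem*{Rmk}{Remark}

\begin{document}

\begin{abstract}
We show that a closed topological manifold is homeomorphic to a real algebraic set if and only if it can be triangulated. This extends the theorems of Nash and Tognoli for smooth manifolds and of Akbulut, King and Taylor for PL manifolds to the largest possible class. The proof uses bordism of singular spaces whose links satisfy a parity condition.

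More generally, a homology manifold is homeomorphic to a real algebraic set exactly when its one-point compactification can be triangulated. We also allow isolated singular points whose links bound.
\end{abstract}

\maketitle

\section{Introduction}

We determine which topological manifolds are homeomorphic to real algebraic sets. A closed manifold has such an algebraic model if and only if it is homeomorphic to a simplicial complex. The algebraic set may be singular, as it has to be when the manifold is not smoothable. The result holds for all integral homology manifolds, compact or not: A model exists if and only if the one-point compactification is triangulable (Theorem~\ref{main}).

For a closed manifold $M$ of dimension at least $5$, the work of Galewski--Stern~\cite{GS} and Matumoto~\cite{Mat} turns this into a cohomological criterion. The only obstruction to an algebraic model is a Bockstein of the Kirby--Siebenmann class. For instance, all closed orientable $5$-manifolds and all closed simply connected $6$-manifolds are homeomorphic to real algebraic sets.

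Closed smooth manifolds have algebraic models by Nash~\cite{Nash} and Tognoli~\cite{Tog}. Akbulut and King~\cite{AK} found models for a class of singular spaces called $A$-spaces, and Akbulut and Taylor~\cite{AT} showed that PL manifolds belong to this class; see also the survey~\cite{Akb}. On the other hand, algebraic sets are triangulable, and Manolescu~\cite{Man} proved that there are non-triangulable closed manifolds in every dimension $n\geq 5$. This leaves the manifolds which are triangulable but carry no PL structure. They also exist in every dimension $n\geq 5$. Some of them are visibly $A$-spaces, such as the product of a circle with the $E_8$-plumbing whose boundary is coned off. To our knowledge the general case has remained open.

The method resembles Weber's construction of Euler homology~\cite{Web}, which builds on Akin~\cite{Akin} and on Kreck's stratifolds~\cite{Kreck}. There one forms a bordism theory of singular spaces by requiring links to have even Euler characteristic. A single parity then decides whether a space can be coned off, and Stiefel--Whitney classes describe the bordism groups. We impose the Euler condition on the closure of each stratum separately, along the strata of one dimension less. In the resulting theory a homology sphere bounds as soon as its $0$-dimensional strata have even Euler characteristic. The main step is to show that these parities can always be corrected, by a geometric form of Gaussian elimination.

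The closest earlier work is~\cite{AT}. It constructs a classifying space for $A$-structures and splits $BPL$ off it, the other factor being a product of spaces $K(\Zz,i)$. The links used there are PL spheres, whereas we have to deal with singular homology spheres and their fundamental groups. Our argument works directly on a triangulation and does not use~\cite{AT}. It does rely on the theorem of Akbulut and King, on the double suspension theorem and on the approximation of cell-like maps. The device of replacing the dual cones of a homology manifold by acyclic or contractible pieces is due to Cohen~\cite{Coh}, Sato~\cite{Sato} and Sullivan~\cite{SulS}.

\section{Even stratifolds}

We use a variant of the regular stratifolds of~\cite{Kreck,Web} in which the links come from a fixed list and every stratum has a product neighborhood. No results about stratifolds are assumed.

Homology has integer coefficients unless others are indicated. A \emph{homology $n$-manifold} is a locally compact Hausdorff space with the local homology groups of $\R^n$ at every point. A \emph{homology $n$-sphere} is a compact homology $n$-manifold with the homology of $S^n$. It need not be a manifold. We write $\R_+=(0,\infty)$. The open cone on $L$ is $cL=L\times[0,\infty)/L\times\{0\}$, its vertex is $*$, and $c_\varepsilon L$ is the closed subcone of radius $\varepsilon$.

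\begin{Def}\label{defstrat}
We define \emph{link systems} $\LL=(L_1,\dots,L_m)$, \emph{$\LL$-stratifolds} and their isomorphisms by induction on $m$. For $m=0$ we take smooth manifolds without boundary and diffeomorphisms.

For $m>0$ we require that $\LL'=(L_1,\dots,L_{m-1})$ is a link system and that $L_m$ is a nonempty compact $\LL'$-stratifold with $\dim L_m\geq\dim L_j$ for all $j<m$. We call $d_m=\dim L_m+1$ the \emph{degree} of $L_m$. An $n$-dimensional $\LL$-stratifold is a locally compact Hausdorff space $X$ with countable basis, together with
\begin{itemize}
\item a closed subset $X_m$, possibly empty, with the structure of a smooth manifold of dimension $n-d_m$,
\item the structure of an $n$-dimensional $\LL'$-stratifold on $X\setminus X_m$,
\item a germ along $X_m\times\{*\}$ of open embeddings $X_m\times cL_m\to X$ which sends $(x,*)$ to $x$ and which, away from $X_m\times\{*\}$, is an isomorphism between open subsets of $X_m\times L_m\times\R_+$ and $X\setminus X_m$.
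\end{itemize}
An \emph{isomorphism} is a homeomorphism which is a diffeomorphism on $X_m$, is an isomorphism on the complement, and commutes with the germs.
\end{Def}

Open subsets and products with smooth manifolds inherit this structure, as the induction requires. Structures which agree on the overlaps of an open covering patch together. The space $X$ is the disjoint union of smooth \emph{strata} $X_0,\dots,X_m$, where $X_0$ is open and $X_j$ has codimension $d_j$ for $j\geq1$. The points of $X_j$ are said to have \emph{type} $L_j$. All other strata near such a point have larger dimension than $X_j$. Being locally a product of a Euclidean space and a cone, $X$ is by induction a finite-dimensional ANR. If the list $\LL$ is extended, we regard the additional strata of $X$ as empty.

\begin{Def}
An \emph{$\LL$-stratifold with boundary} is a compact Hausdorff pair $(T,\partial T)$ with $\LL$-stratifold structures on $\Int T=T\setminus\partial T$ and on $\partial T$, together with an open collar $\partial T\times(-\delta,0]\to T$ which is an isomorphism onto its image on $\partial T\times(-\delta,0)$. Compact stratifolds without boundary are called \emph{closed}, and those of the form $\partial T$ are said to \emph{bound}.
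\end{Def}

\begin{Ex}\label{excone}
Let $S$ be a nonempty closed $\LL$-stratifold with $\dim S\geq\dim L_j$ for all $j$. Then $(\LL,S)$ is a link system, and $c_1S$ is an $(\LL,S)$-stratifold with boundary $S$. This does not mean that $S$ bounds as an $\LL$-stratifold.
\end{Ex}

All corners occurring below have the form (closed stratifold)$\,\times\,$(plane sector), and we straighten them in the second factor.

Let $T$ be an $\LL$-stratifold with boundary. Its last stratum $N=T_m$ is a compact manifold with boundary. So the germ along $N$ is defined on $N\times c_\varepsilon L_m$ for small $\varepsilon$, and it is a product on a small collar of $\partial T$. Removing the open tube gives a decomposition
\begin{equation}\label{decomp}
T=T'\cup_{N\times L_m}(N\times c_\varepsilon L_m),
\end{equation}
where $T'$ is an $\LL'$-stratifold with boundary and $N\times L_m\subseteq\partial T'$.

This is how Akbulut and King build their spaces. An \emph{$A_0$-space} is a compact smooth manifold, possibly with boundary. An \emph{$A_k$-space} is obtained from an $A_{k-1}$-space $T'$ by attaching finitely many products $N_i\times c_1\Sigma_i$ along disjoint structure-preserving embeddings $N_i\times\Sigma_i\to\partial T'$ of codimension zero. Here the $N_i$ are compact smooth manifolds, and each $\Sigma_i$ has to be the boundary of a compact $A_{k-1}$-space. The new boundary consists of the rest of $\partial T'$ and the $\partial N_i\times c_1\Sigma_i$.

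\begin{Thm}[Akbulut--King \cite{AK}]\label{thmAK}
The interior of a compact $A_k$-space is homeomorphic to a real algebraic set.
\end{Thm}

We call a link system \emph{bounding} if every $L_j$ bounds as an $(L_1,\dots,L_{j-1})$-stratifold.

\begin{Cor}\label{corAK}
If $\LL$ is bounding and $T$ is an $\LL$-stratifold with (possibly empty) boundary, then $\Int T$ is homeomorphic to a real algebraic set.
\end{Cor}

\begin{proof}
Choose a zero bordism for each link. Apply~\eqref{decomp} to the strata with index $m,m-1,\dots,1$ in turn. At each step use one radius for $T$, for the links and for their zero bordisms, which is possible since there are only finitely many of them. Then the attaching maps preserve the decompositions, and $T$ becomes an $A_m$-space.
\end{proof}

We now introduce the condition which will force a link system to be bounding.

\begin{Def}
Let $T$ be a compact $k$-dimensional $\LL$-stratifold, possibly with boundary. Its \emph{parity vector} $a(T)$ has the coordinates
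\[
a_j(T)=\chi(T_j)=|T_j| \mod 2,
\]
indexed by those $j\geq1$ for which $d_j=k$. A link system is called \emph{even} if every $L_j$ is a homology sphere of dimension at least $3$ with $a(L_j)=0$. An \emph{even stratifold} is an $\LL$-stratifold for an even system $\LL$.
\end{Def}

Every even stratifold without boundary is a homology manifold. The stratifications which come from triangulated manifolds are usually not even.

\begin{Ex}
Let $W$ be a compact contractible smooth $4$-manifold whose boundary $\Sigma$ is not simply connected. Then $L=W\cup c_1\Sigma$ is a homology sphere with one point of type $\Sigma$. It does not bound as a $(\Sigma)$-stratifold, since a compact $1$-manifold has an even number of boundary points. By Theorem~\ref{thmCE} below, the suspension of $L$ is a triangulated $5$-manifold having $L$ as a vertex link.
\end{Ex}

\section{Bordism of even stratifolds}

In this section $\LL$ is an even link system, and all homology and cohomology groups have coefficients $\Zz$. We detect zero bordant $\LL$-stratifolds by characteristic numbers.

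An $n$-dimensional $\LL$-stratifold $X$ without boundary is an ANR homology manifold. So Poincar\'e duality identifies $H^i(X)$ with the dual of $H^{n-i}_c(X)$ \cite[Chapter~V]{Bre}. Define the total Wu class $v(X)$ by
\[
\langle v(X)\cup x,[X]\rangle=\langle\Sq x,[X]\rangle\qquad\text{for all }x\in H^*_c(X),
\]
and put $w(X)=\Sq v(X)$. For closed smooth manifolds this is the total Stiefel--Whitney class, by Wu's theorem. If $T$ has a boundary, we set $w(T)=w(\Int T)\in H^*(\Int T)=H^*(T)$.

\begin{Lem}\label{lemw}
We have $w(T)|_{\partial T}=w(\partial T)$. If a stratum $X_j$ of $X$ is a closed manifold, then $w(X)|_{X_j}=w(X_j)$.
\end{Lem}

\begin{proof}
Extension by zero commutes with $\Sq$ and with evaluation on the fundamental class. Hence $v$ and $w$ are compatible with restriction to open subsets. Both statements concern an open subset $N\times U$, with $N$ closed and $U$ a point, an open interval or an open cone on a homology sphere. The group $H^*_c(U)$ is generated by a single class $u$, so $\Sq u=u$. Every class in $H^*_c(N\times U)$ has the form $x\times u$, and $\Sq(x\times u)=\Sq x\times u$. Thus $v(N\times U)=v(N)\times1$.
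\end{proof}

The parity condition enters in the next lemma. We write $H^{BM}_*$ for Borel--Moore homology.

\begin{Lem}\label{lemclass}
Every stratum $X_j$ of a closed $\LL$-stratifold $X$ determines a class $[X_j]\in H_{\dim X_j}(X)$, which is the usual fundamental class if $X_j$ is compact. If $X=\partial T$, then $[X_j]$ maps to zero in $H_*(T)$.
\end{Lem}

\begin{proof}
First let $X$ be any $\LL$-stratifold without boundary. Put $r=\dim X_j$, and let $Z$ be the union of the strata of dimension less than $r$. The sets $Z$ and $Z\cup X_j$ are closed in $X$, and there is an exact sequence
\[
0\to H^{BM}_r(Z\cup X_j)\to H^{BM}_r(X_j)\xrightarrow{\partial}H^{BM}_{r-1}(Z).
\]
For dimension reasons, the last group injects into $H^{BM}_{r-1}$ of the union of the $(r-1)$-dimensional strata. If $j=0$ there are no such strata. Otherwise let $X_i$ be one of them. Near a point of $X_i$, the set $Z\cup X_j$ consists of $\R^{r-1}$ with one half-space attached for each point of the finite set $(L_i)_j$. So the boundary of the fundamental class of $X_j$ has coefficient $a_j(L_i)=0$ along $X_i$. The fundamental class therefore extends uniquely over $Z\cup X_j$. We let $[X_j]$ be its image in $H^{BM}_r(X)$.

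By uniqueness, the construction is compatible with open subsets and with products with an interval. Applied to $\Int T$ it gives a class in $H^{BM}_*(\Int T)=H_*(T,\partial T)$. Restriction to the collar shows that the boundary of this class is $[(\partial T)_j]$.
\end{proof}

The \emph{characteristic numbers} of a closed $\LL$-stratifold $X$ are the numbers
\[
\langle w_{i_1}(X)\cdots w_{i_s}(X),[X_j]\rangle\in\Zz,\qquad 0\leq j\leq m,\quad i_1+\dots+i_s=\dim X_j.
\]

\begin{Thm}\label{thmbord}
A closed $\LL$-stratifold bounds if and only if all its characteristic numbers vanish.
\end{Thm}

\begin{proof}
The numbers of a boundary vanish by Lemmas~\ref{lemw} and~\ref{lemclass}. In particular, bordant stratifolds have the same numbers.

For the converse we use induction on the largest $j$ with $X_j\neq\emptyset$. This stratum is a closed manifold, and by Lemma~\ref{lemw} its Stiefel--Whitney numbers are characteristic numbers of $X$. By Thom's theorem~\cite{Thom} there is a compact smooth manifold $W$ with $\partial W=X_j$. If $j=0$ we are done. Otherwise attach $W\times c_\varepsilon L_j$ to $X\times[0,1]$ along $(X_j\times c_\varepsilon L_j)\times\{1\}$. This is a bordism from $X$ to
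\[
X'=\bigl(X\setminus(X_j\times\Int c_\varepsilon L_j)\bigr)\cup(W\times L_j).
\]
The strata of $X'$ with index at least $j$ are empty, and its characteristic numbers vanish. So $X'$ bounds, and hence $X$ does.
\end{proof}

\begin{Cor}\label{corsphere}
Let $S$ be a closed $\LL$-stratifold which is a homology sphere of dimension $k\geq1$. Then $S$ bounds if and only if $a(S)=0$.
\end{Cor}

\begin{proof}
The Wu classes $v_i(S)$ vanish for $0<i<k$ because $H^i(S)=0$, and $v_k(S)=0$ because $\Sq^k$ is zero on $H^0$. Thus $w(S)=1$. The only characteristic numbers left are the coordinates of $a(S)$.
\end{proof}

Applying this to $L_j$ and the even system $(L_1,\dots,L_{j-1})$, we obtain:

\begin{Cor}\label{coreven}
Every even link system is bounding.
\end{Cor}

\section{Even resolutions}\label{secres}

In this section we replace a triangulated homology manifold by an even stratifold. We first describe how stratifolds are assembled along a simplicial complex. Then we choose the pieces.

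Let $K$ be a finite simplicial complex with vertex set $V$ whose maximal simplices all have dimension $n\geq1$. We regard simplices as subsets of $V$, we include the empty simplex, and we put $\codim\sigma=n-\dim\sigma$. For $x\in[0,\infty)^V$ let $|x|$ be the sum of the coordinates. Let $C_\sigma$ be the set of all $x\in[0,\infty)^V$ whose support is a simplex of the link $\Lk\sigma$. This is the open cone on
\[
|\Lk\sigma|=\{x\in C_\sigma\mid |x|=1\},
\]
and $|\Lk\emptyset|=|K|$. For $\rho\in\Lk\sigma$ we have the open subset
\[
C_\sigma(\rho)=\{x\in C_\sigma\mid x_v>0\text{ for all }v\in\rho\}=\R_+^\rho\times C_{\sigma\cup\rho}.
\]

We construct closed stratifolds $S_\sigma$ of dimension $\codim\sigma-1$, by induction on the codimension. Once $S_\sigma$ has been constructed for some $\sigma\neq\emptyset$, we choose a \emph{filling} $D_\sigma$. This is any stratifold with boundary $S_\sigma$, and the link system may be extended for the purpose. For $\codim\sigma=0$ we take $S_\sigma=\emptyset$ and $D_\sigma=pt$. We write
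\[
\hD_\sigma=D_\sigma\cup(S_\sigma\times[0,\infty))
\]
for the filling with an outer collar attached.

\begin{Prop}\label{propassembly}
The fillings $D_\tau$ with $\tau\supsetneq\sigma$ determine a closed stratifold $S_\sigma$ and a continuous map $q_\sigma\colon S_\sigma\to|\Lk\sigma|$ with the following properties, for every nonempty $\rho\in\Lk\sigma$.
\begin{enumerate}
\item The preimage of the open star of $\rho$ is isomorphic to $\Int\rho\times\hD_{\sigma\cup\rho}$.
\item Under this isomorphism, the preimage of $y\in\Int\rho$ is $\{y\}\times D_{\sigma\cup\rho}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $\lambda(t)=\exp(t-e^{1/t})$ for $t>0$ and $\lambda(t)=0$ for $t\leq0$. This function is smooth and restricts to a diffeomorphism of $\R_+$. The vector field
\[
(\lambda/\lambda')\,\partial_t=(1+t^{-2}e^{1/t})^{-1}\,\partial_t
\]
on $\R_+$ extends by zero to a bounded smooth vector field on $\R$. Its flow at time $\log r$ defines a smooth action $(r,t)\mapsto r\cdot t$ of the group $\R_+$ on $\R$. It fixes all $t\leq0$ and satisfies $\lambda(r\cdot t)=r\lambda(t)$.

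Let $\R_+$ act on $\hD_\tau$ in this way on the outer collar and trivially on $D_\tau$. Define $p_\tau\colon\hD_\tau\to C_\tau$ by $p_\tau=0$ on $D_\tau$ and $p_\tau(s,t)=\lambda(t)q_\tau(s)$ on the collar. This map is proper and equivariant. We carry the following statement through the induction. It is trivial in codimension $0$.

\smallskip
\noindent$(*)$ \emph{As a set, $\hD_\tau$ is the disjoint union of the sets $\R_+^\rho\times D_{\tau\cup\rho}$ over all $\rho\in\Lk\tau$, including $\rho=\emptyset$. The map $p_\tau$ is the projection to the first factor, and $\R_+$ acts by scaling this factor. For every $\rho$, the resulting bijection $\R_+^\rho\times\hD_{\tau\cup\rho}\to p_\tau^{-1}(C_\tau(\rho))$ is an isomorphism of stratifolds.}
\smallskip

Assume $(*)$ for all $\tau\supsetneq\sigma$. Let $E$ be the disjoint union of the sets $\R_+^\rho\times D_{\sigma\cup\rho}$ over all nonempty $\rho\in\Lk\sigma$, and let $p\colon E\to C_\sigma\setminus\{0\}$ be the projection. By $(*)$,
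\[
U_\rho:=p^{-1}(C_\sigma(\rho))=\R_+^\rho\times\hD_{\sigma\cup\rho},
\]
and we give this set the product structure. The intersection $U_\rho\cap U_{\rho'}$ is empty or equal to $U_{\rho\cup\rho'}$. Again by $(*)$, it is open in both sets and inherits its own structure from both. So the structures patch together. The space $E$ is Hausdorff and $p$ is proper, because this is true over each $C_\sigma(\rho)$. Hence $E$ is a stratifold and $S_\sigma:=p^{-1}(|\Lk\sigma|)$ is compact. We let $q_\sigma$ be the restriction of $p$.

The action of $\R_+$ identifies $E$ with $S_\sigma\times\R_+$ as a space. Consider the map
\[
U_\rho\to\Int\rho\times\hD_{\sigma\cup\rho}\times\R_+,\qquad
(y,z)\mapsto\bigl(y/|y|,\ |y|^{-1}\cdot z,\ |y|+|p_{\sigma\cup\rho}(z)|\bigr).
\]
It is an isomorphism. This is clear over $\Int D_{\sigma\cup\rho}$. Over the two-sided collar $S_{\sigma\cup\rho}\times(-\delta,\infty)$ it is the product of the identity of $S_{\sigma\cup\rho}$ with the diffeomorphism
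\[
(y,t)\mapsto\bigl(y/|y|,\ t',\ |y|(1+\lambda(t'))\bigr),\qquad t'=|y|^{-1}\cdot t.
\]
The first two components are constant on orbits, and the last one is $|p|$. So the first two identify $S_\sigma\cap U_\rho$ with $\Int\rho\times\hD_{\sigma\cup\rho}$. The transition maps between these charts become isomorphisms after taking the product with the identity of $\R_+$, hence they are isomorphisms. Thus $S_\sigma$ is a closed stratifold satisfying (1) and (2), and $E\cong S_\sigma\times\R_+$ as stratifolds.

After $D_\sigma$ has been chosen, we identify $\hD_\sigma\setminus D_\sigma$ with $E$ by $(s,t)\mapsto\lambda(t)\cdot s$. This gives $(*)$ for $\sigma$.
\end{proof}

By (1) and (2), the points in $0$-dimensional strata of $S_\sigma$ lie over the vertices of $\Lk\sigma$, and
\begin{equation}\label{eqsum}
a(S_\sigma)=\sum_{v\text{ vertex of }\Lk\sigma}a(D_{\sigma\cup\{v\}}).
\end{equation}

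Call a nonempty simplex $\sigma$ \emph{regular} if its link has the homology of a sphere of dimension $\codim\sigma-1$. From now on we assume that all simplices of positive dimension are regular. This says that $|K|\setminus V$ is a homology manifold.

\begin{Lem}\label{lemsphere}
Let $\sigma$ be regular. If the fillings $D_\tau$ with $\tau\supsetneq\sigma$ are contractible $\LL$-stratifolds for an even system $\LL$, then $S_\sigma$ is a homology sphere.
\end{Lem}

\begin{proof}
The space $S_\sigma$ is a homology manifold. The map $q_\sigma$ is a surjection of compact ANRs with contractible fibers. By the Vietoris--Begle theorem it induces an isomorphism in homology.
\end{proof}

We would like to fill $S_\sigma$ by its cone, but the link system stays even only if $a(S_\sigma)=0$. If $S_\sigma$ has an odd number of points of some type, we use $S_\sigma$ itself to produce a substitute for these points.

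\begin{Lem}\label{lemsubst}
Let $\LL$ be an even system with all degrees at most $k$. Let $S$ be an $\LL$-stratifold which is a homology $k$-sphere, and let $x\in S$ be a point of type $L_j$ with $d_j=k$. Then there are a smooth homology $(k-1)$-sphere $\Sigma$ and a contractible $(\LL,\Sigma)$-stratifold $P$ with boundary $L_j$ such that
\begin{enumerate}
\item $P$ has exactly two points of type $\Sigma$,
\item for each $i$ with $d_i=k$, it has as many points of type $L_i$ as $S\setminus\{x\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Note that $k\geq4$. Let $P_0$ be obtained from $S$ by removing a small open cone around $x$, so that $\partial P_0=L_j$. Since $S$ is a connected orientable homology manifold, $H_k(S)\to H_k(S,S\setminus\{x\})$ is an isomorphism. Hence $P_0$ is acyclic. We have to kill its fundamental group.

In a decomposition~\eqref{decomp} of an even stratifold, $H_i(T,T')\cong H_{i-d_m}(N)=0$ for $i\leq3$. If $T$ is connected, then so is $T'$. In that case $\pi_1(T')\to\pi_1(T)$ is onto by van Kampen's theorem, because $L_m$ is connected. Removing the tubes around all singular strata in turn, we find a compact connected smooth $k$-manifold $Q\subseteq P_0$ such that $H_1(Q)=0$ and $\pi_1(Q)\to\pi_1(P_0)$ is onto.

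We now use a standard handle argument. Take a handle decomposition of $Q$ with one $0$-handle. The boundary map from $2$-chains to $1$-chains is onto. Since $k\geq4$, we can slide the $2$-handles over each other until some of them map to a basis of the $1$-chains. Let $A$ be the union of these $2$-handles with the $0$-handle and all $1$-handles, pushed into the interior of $Q$. Then $A$ is acyclic and $\pi_1(A)\to\pi_1(Q)$ is onto. The boundary $\Sigma=\partial A$ is a homology sphere. The map $\pi_1(\Sigma)\to\pi_1(A)$ is onto, since the dual handles have index at least $k-2\geq2$.

It follows that
\[
P_1=(P_0\setminus\Int A)\cup c_1\Sigma\cong P_0/A
\]
is acyclic and simply connected, and that $A\cup c_1\Sigma$ is a simply connected homology $k$-sphere. Let $P$ be the connected sum of these two spaces, formed in their open strata. It is a simply connected acyclic ANR, hence contractible. Each summand contributes one point of type $\Sigma$, and the other singular points are those of $P_0$.
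\end{proof}

\begin{Thm}\label{thmres}
There are an even link system $\LL$ with all degrees less than $n$ and contractible fillings $D_\tau$ for all simplices $\tau$ of positive dimension, such that the $D_\tau$ are $\LL$-stratifolds and $a(S_v)=0$ for every regular vertex $v$.
\end{Thm}

\begin{proof}
We show the following for $k=0,\dots,n-1$: There are an even system with all degrees at most $k$ and contractible fillings $D_\tau$ for $\codim\tau\leq k$, such that $a(S_\sigma)=0$ for all regular $\sigma$ of codimension $k+1$. For $k=0$ we take the empty system. Assume the statement for $k-1$.

\emph{Choice of the fillings:}

Let $\codim\tau=k$. By Lemma~\ref{lemsphere} and the induction hypothesis, $S_\tau$ is a homology $(k-1)$-sphere with $a(S_\tau)=0$. If $k\leq3$, the link system is still empty. So $S_\tau$ is a smooth standard sphere, and we let $D_\tau$ be a disk. In this case the parity vectors have no coordinates, and the step is complete. If $k\geq4$, we append each $S_\tau$ to the link system, which stays even, and put $D_\tau=c_1S_\tau$.

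\emph{Correction of the parities:}

Suppose that $b=a(S_\sigma)\neq0$ for some regular $\sigma$ of codimension $k+1$. Choose $j$ with $b_j=1$ and a point of type $L_j$ in the homology sphere $S_\sigma$. Let $\Sigma$ and $P$ be given by Lemma~\ref{lemsubst}. We append $\Sigma$ to the link system, which stays even since $\Sigma$ is smooth. All previous parity vectors get the new coordinate $0$. With $e_j$ denoting the $j$-th unit vector, we have
\[
a(P)=b+e_j.
\]

In every $D_\tau$ with $\codim\tau=k$, replace a small closed cone around each point of type $L_j$ by a copy of $P$. This is done only once: The points of type $L_j$ inside the copies of $P$ are kept. The collared boundary of $D_\tau$ is unchanged. The filling remains contractible, since we have exchanged contractible pieces with the same collared boundary. Its parity vector is transformed by the linear map
\[
\Phi(a)=a+a_j\,(e_j+a(P))=a+a_j\,b.
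\]

We assemble the spaces $S_{\sigma'}$ with $\codim\sigma'=k+1$ anew from the new fillings. By~\eqref{eqsum}, their parity vectors are also transformed by $\Phi$. Now $\Phi(0)=0$ and $\Phi(b)=b+b=0$. So the number of regular $\sigma'$ with $a(S_{\sigma'})\neq0$ has decreased. After finitely many repetitions it is zero.
\end{proof}

\section{Algebraic models}\label{secmodels}

It remains to see that the resolution has not changed the homeomorphism type. We use two results of geometric topology. The first is the polyhedral form of the double suspension theorem.

\begin{Thm}[Cannon \cite{Can}, Edwards \cite{Edw}; see also \cite{GS}]\label{thmCE}
A simplicial complex which is a homology manifold of dimension at least $5$ is a topological manifold if the links of all vertices are simply connected.
\end{Thm}

\begin{Thm}[Siebenmann \cite{Sie}]\label{thmSie}
Let $q\colon M\to N$ be a proper cell-like map between metric topological $n$-manifolds without boundary, $n\geq5$, and let $\varepsilon\colon M\to\R_+$ be continuous. Then there is a homeomorphism $h\colon M\to N$ with $d(h(y),q(y))<\varepsilon(y)$ for all $y\in M$.
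\end{Thm}

A proper map whose fibers are contractible ANRs is cell-like. Theorem~\ref{thmCE} implies that $\R\times cL$ is a topological manifold for every triangulable homology sphere $L$. Indeed, if $\dim L\leq2$ then $L$ is a sphere. Otherwise the theorem applies to the double suspension of $L$, which contains $\R\times cL$ as an open subset.

Let $n\geq5$, and let $K$, $\LL$ and the fillings be as in Theorem~\ref{thmres}. For every vertex $v$, regular or not, we append $S_v$ to $\LL$ and put $D_v=c_1S_v$. Proposition~\ref{propassembly} for the empty simplex gives a closed $n$-dimensional stratifold $Y=S_\emptyset$ and a map $q\colon Y\to|K|$ with $q^{-1}(v)=D_v$.

\begin{Prop}\label{prophomeo}
Let $F\subseteq V$. Then $Y\setminus\bigcup_{v\in F}D_v$ is homeomorphic to $|K|\setminus F$. If $S_v$ bounds as an $\LL$-stratifold for every vertex $v\notin F$, then $|K|\setminus F$ is homeomorphic to a real algebraic set.
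\end{Prop}

\begin{proof}
The space $Y^*=Y\setminus\bigcup_{v\in V}D_v$ is an $n$-dimensional $\LL$-stratifold, and all degrees in $\LL$ are less than $n$. So each of its singular points has a neighborhood $\R^i\times cL_j$ with $i\geq1$. The homology sphere $L_j$ is homeomorphic to a compact real algebraic set by Corollaries~\ref{coreven} and~\ref{corAK}, hence it is triangulable. Thus $Y^*$ is a topological manifold. So is $|K|\setminus V$, since the links of simplices of positive dimension are triangulated homology spheres.

The map $q\colon Y^*\to|K|\setminus V$ is proper, and its fibers are contractible ANRs. By Theorem~\ref{thmSie} there is a homeomorphism $h\colon Y^*\to|K|\setminus V$ with
\[
d(h(y),q(y))<d(q(y),V)\qquad\text{for all }y\in Y^*.
\]
If $y$ approaches $D_v$, then $q(y)$ and hence $h(y)$ tend to $v$. Let $\overline Y$ be obtained from $Y$ by collapsing each $D_v$ to a point. Then $h$ extends to a continuous bijection $\overline Y\to|K|$, which is a homeomorphism by compactness. Each $D_v$ is a closed cone with an outer collar, so collapsing it does not change the homeomorphism type. This proves the first statement.

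Under the second hypothesis, $\LL$ extended by the $S_v$ with $v\notin F$ is a bounding link system. The space $Y\setminus\bigcup_{v\in F}\Int D_v$ is a stratifold with boundary for this system, and its interior is $Y\setminus\bigcup_{v\in F}D_v$. So Corollary~\ref{corAK} applies.
\end{proof}

We can now prove the main result.

\begin{Thm}\label{main}
For a homology $n$-manifold $X$, in particular for a topological $n$-manifold without boundary, the following are equivalent.
\begin{enumerate}
\item $X$ is homeomorphic to a real algebraic set.
\item $X$ is homeomorphic to a semialgebraic set.
\item The one-point compactification of $X$ is homeomorphic to a finite simplicial complex.
\end{enumerate}
\end{Thm}

\begin{proof}
Clearly (1) implies (2). A locally compact semialgebraic set has a semialgebraic one-point compactification, and compact semialgebraic sets are triangulable \cite[Sections~2.5 and~9.2]{BCR}. So (2) implies (3).

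Assume (3), and let $n\geq1$, the case $n=0$ being trivial. Then $X=|K|\setminus F$ for a finite complex $K$, where $F$ is empty if $X$ is compact and consists of the vertex at infinity otherwise. Since $X$ is a homology $n$-manifold and is dense in $|K|$, all maximal simplices have dimension $n$, and all nonempty simplices except possibly the vertex in $F$ are regular.

Let $n\geq5$, and apply Theorem~\ref{thmres}. For $v\notin F$, the stratifold $S_v$ is a homology sphere by Lemma~\ref{lemsphere}, and $a(S_v)=0$. It bounds by Corollary~\ref{corsphere}. Now (1) follows from Proposition~\ref{prophomeo}.

Let $n\leq4$. The links of simplices of positive dimension have dimension at most $2$, so they are PL spheres. Removing small open cones around the vertices leaves a compact PL manifold of dimension at most $4$, which is smoothable. The link of a vertex $v\notin F$ is a sphere or a closed $3$-manifold, and it bounds a smooth manifold. So $X$ is the interior of an $A_1$-space, and Theorem~\ref{thmAK} gives (1).
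\end{proof}

Let $\Theta$ be the homology cobordism group of oriented smooth homology $3$-spheres, and let $\mu\colon\Theta\to\Zz$ be the Rokhlin homomorphism. Denote by $\beta$ the Bockstein homomorphism of the sequence $0\to\ker\mu\to\Theta\to\Zz\to0$, and by $\kappa(M)\in H^4(M;\Zz)$ the Kirby--Siebenmann class.

\begin{Cor}
A closed topological $n$-manifold $M$ is homeomorphic to a real algebraic set if and only if it is triangulable. This is always the case for $n\leq3$. For $n=4$ it holds if and only if $M$ is smoothable. For $n\geq5$ it holds if and only if
\[
\beta\kappa(M)=0\in H^5(M;\ker\mu).
\]
\end{Cor}

\begin{proof}
The first statement is contained in Theorem~\ref{main}, and the others are the known criteria for triangulability. Manifolds of dimension at most $3$ are triangulable by the theorems of Rad\'o and Moise. A triangulated $4$-manifold is PL by Perelman's solution of the Poincar\'e conjecture, hence smoothable. The criterion for $n\geq5$ is the theorem of~\cite{GS} and~\cite{Mat}.
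\end{proof}

\begin{Ex}
Let $n\geq5$, and suppose that $H^5(M;\Z)$ has no element of order $2$. Then $\kappa(M)$ lifts to an integral class. The homomorphism $\Z\to\Theta$ given by the Poincar\'e sphere lifts it to $H^4(M;\Theta)$, so $\beta\kappa(M)=0$. Hence $M$ is homeomorphic to a real algebraic set. This covers all closed orientable $5$-manifolds and all closed simply connected $6$-manifolds.
\end{Ex}

\begin{Rmk}
The homeomorphism in Theorem~\ref{main} comes from Theorem~\ref{thmSie}. We do not claim that it is piecewise linear for the given triangulation.
\end{Rmk}

\section{Algebraic models with isolated singular points}

Akbulut and King~\cite{AKiso} showed that a compact smooth manifold with cones attached to its boundary has an algebraic model if the links of the cone points bound. Our construction gives the same conclusion without smoothness. We say that a compact polyhedron $L$ \emph{bounds a homology $n$-manifold} if it is PL homeomorphic to the link of a point $v'$ in a compact polyhedron which is a homology $n$-manifold away from $v'$.

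\begin{Thm}
Let $K$ be a finite complex whose maximal simplices have dimension $n\geq5$, and let $|K|\setminus V$ be a homology manifold. Let $F\subseteq V$, and suppose that the link of every non-regular vertex $v\notin F$ bounds a homology $n$-manifold. Then $|K|\setminus F$ is homeomorphic to a real algebraic set.
\end{Thm}

\begin{proof}
After subdividing, we may assume that the non-regular vertices have disjoint closed stars. For each non-regular $v\notin F$, choose a complex $K_v$ with a vertex $v'$ as in the hypothesis. Passing to a common subdivision of the two links, we may assume that $\Lk v=\Lk v'$ as simplicial complexes.

We apply Theorem~\ref{thmres} to the disjoint union of $K$ and all $K_v$. In doing so we can arrange that
\[
D_{\{v\}\cup\rho}=D_{\{v'\}\cup\rho}\qquad\text{for all nonempty }\rho\in\Lk v.
\]
Indeed, if this holds for all simplices properly containing $\rho$, then $S_{\{v\}\cup\rho}=S_{\{v'\}\cup\rho}$. We fill both by the same disk, or we append this link only once and fill both by its cone. The correction of the parities is then carried out in the same way in the two copies.

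It follows that $S_v=S_{v'}$. Consider the part of $Y$ over $|K_v|$, and remove the interiors of the cones $D_u$ for all vertices $u$ of $K_v$. What remains is an $\LL$-stratifold whose boundary is the disjoint union of the $S_u$. The vertices $u\neq v'$ are regular, so these $S_u$ bound by Corollary~\ref{corsphere}. Hence $S_{v'}=S_v$ bounds. Thus $S_v$ bounds for every vertex $v\notin F$ of $K$, and Proposition~\ref{prophomeo} applied to $K$ completes the proof.
\end{proof}

Sullivan~\cite{SulE} showed that every link in a real algebraic set has even Euler characteristic. This is weaker than the hypothesis above, and we do not decide whether it suffices for these spaces.

\end{document}
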